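\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\til}{\widetilde}
\newcommand{\ep}{\epsilon}
\newcommand{\Teich}{\operatorname{Teich}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Cannon-Thurston Maps and Uniform H\"older Bounds]{Cannon-Thurston Maps, Pinched Curvature and Uniform H\"older Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Cannon-Thurston maps for surface groups of $3$-manifolds of pinched negative curvature, with no hypothesis on the geometry of the ends. The construction is quantitative. The Cannon-Thurston curve of any surface Kleinian group can be reparametrized to be $\alpha$-H\"older for every $\alpha<1/2$, with a constant depending only on $\alpha$, the topology and the injectivity radius at the base point. Consequently, geometric limits of such groups have locally connected limit sets. We also determine the modulus of continuity of the map itself, up to a power.
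\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{ibdd}, Mj constructs Cannon-Thurston maps for surface Kleinian groups of i-bounded geometry. He later removed the geometric hypothesis \cite{split,kl}, using the model manifold of Minsky and Brock-Canary-Minsky \cite{elc1,elc2}. These theorems concern constant curvature, and they assert continuity for one group at a time. Here we allow the curvature to vary, and we prove an estimate that is uniform over all manifolds of a given topological type and pinching. Neither the model manifold nor the curve complex is used.

The reader will need: \\
1) The basic geometry of CAT$(-1)$ spaces and of pinched Hadamard manifolds \cite{BH,bow-gf}. \\
2) Curvature bounds for branched covers \cite{allcock,soma} and the Kirszbraun theorem of \cite{LS}. \\
3) A connectedness theorem of Tholozan and Sagman, quoted as Theorem \ref{TS}.

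\subsection{Statement of Results}

Let $S=\Hy^2/\Gamma$ be an orientable hyperbolic surface of finite area. Write $\til S=\Hy^2$ and $S^1=\partial\til S$. Let $X$ be a complete simply connected Riemannian $3$-manifold with sectional curvatures in $[-\kappa^2,-1]$. Let $\Gamma$ act on $X$ freely and properly discontinuously by isometries, and put $M=X/\Gamma$.

Let $J$ be a point or a compact interval. An equivariant continuous map $F:\til S\times J\to X$ {\bf respects cusps} if, for every parabolic $\gamma\in\Gamma$, we have $d(F(z,t),\gamma F(z,t))\to0$ uniformly in $t$ as $d(z,\gamma z)\to0$. We call $M$ a {\bf $\kappa$-pinched product} if there is an equivariant homeomorphism $\til S\times\R\to X$ whose restriction to each $\til S\times J$ respects cusps.

A {\bf surface Kleinian group} is a discrete faithful representation $\Gamma\to PSL_2(\mathbb C)$ taking parabolics to parabolics. Accidental parabolics are allowed. By Bonahon's theorem \cite{bonahon}, the quotient is a $1$-pinched product. For closed $S$ and orientable $M$, the product structure is automatic in variable curvature too, by tameness \cite{bow-tame}.

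\smallskip

\noindent{\bf Theorem \ref{ct}:} {\it Let $M$ be a $\kappa$-pinched product. Every equivariant map $i:\til S\to X$ that respects cusps, for instance the inclusion of a level surface, extends continuously to $\til S\cup S^1\to X\cup\partial X$. The limit set is the image of the boundary map $\phi:S^1\to\partial X$, and is locally connected.}

\smallskip

For $o\in X$ let $d_o(\xi,\eta)=e^{-(\xi|\eta)_o}$ be the visual metric on $\partial X$ \cite{bourdon}. In the ball model of $\Hy^3$ centred at $o$, it is half the chordal metric. A point is {\bf $\ep$-thick} if every nontrivial element of $\Gamma$ moves it by at least $\ep$. Put $q_1=2$, and $q_\kappa=2\kappa(1+2\kappa)$ for $\kappa>1$.

\smallskip

\noindent{\bf Theorem \ref{holder}:} {\it Let $0<\alpha<1/q_\kappa$ and $\ep>0$. There is a constant $C$, depending only on $\alpha,\ep,\kappa$ and the topological type of $S$, with the following property. For every $\kappa$-pinched product and every $\ep$-thick point $o$, there is a homeomorphism $\psi$ of $S^1$ such that}
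$$d_o(\phi\psi(s),\phi\psi(s'))\le C|s-s'|^\alpha\qquad\text{\it for all } s,s'\in S^1.$$

For surface Kleinian groups this gives every exponent below $1/2$. The threshold is sharp, because the curve of a doubly degenerate group fills the sphere. We do not treat $\alpha=1/2$, and we do not claim that $q_\kappa$ is sharp for $\kappa>1$. Reparametrization is necessary: Mj and Series \cite{MS1,MS2} showed that the maps $\phi$ need not be equicontinuous even along an algebraically convergent sequence. The uniformity gives information about groups that may be infinitely generated.

\smallskip

\noindent{\bf Corollary \ref{geomlim}:} {\it Let $G$ be a non-elementary Kleinian group which is a geometric limit of surface Kleinian groups of one topological type. For every $\alpha<1/2$, its limit set is an $\alpha$-H\"older image of the circle. In particular it is locally connected.}

\smallskip

For the original parametrization, fix $z_0\in\til S$ and $o\in X$. Let $\omega(r)$ be the supremum of $d_o(\phi(a),\phi(b))$ over all $a,b$ subtending an angle at most $r$ at $z_0$. Measure the distortion of the orbit by
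$$\delta(N)=\min\{d(o,go): g\in\Gamma,\ d(z_0,gz_0)\ge N\}.$$

\noindent{\bf Theorem \ref{modulus}:} {\it For each $\kappa$-pinched product with base points $z_0,o$, there is $C$ such that for all $N\ge1$,}
$$C^{-1}e^{-\delta(N)}\le\omega(e^{-N})\le Ce^{-\delta(N)/(2+4\kappa)}.$$

The closest earlier results are the following.

\noindent 1) For $\kappa=1$, Theorem \ref{ct} is due to Mj \cite{split,kl}. Earlier cases are due to Floyd \cite{floyd}, Cannon-Thurston \cite{CT}, Minsky \cite{minsky}, McMullen \cite{mcm}, Bowditch \cite{bow-ct} and Mj \cite{ibdd}. We know of no earlier proof in variable curvature without assumptions on the ends. \\
2) For doubly degenerate groups of bounded geometry, Calegari and Loukidou \cite[Section 6]{CL}, crediting McMullen, obtain uniform control of the curve up to reparametrization. Their constants depend on a global lower bound for the injectivity radius. \\
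3) Miyachi \cite{miyachi} estimated $\omega$ for Kleinian groups of bounded geometry. Baker and Riley \cite{BR} bounded $\omega$ from below by distortion, for subgroups of hyperbolic groups. The easy lower bound in Theorem \ref{modulus} is of their kind, and the upper bound is the new part. \\
4) Dular \cite{dular} has recently given surface groups acting discretely on higher-dimensional hyperbolic space with no Cannon-Thurston map. So a restriction on the dimension is needed.

\subsection{Ladders without a Model Manifold}

As in \cite{mitra,ibdd}, we show that a geodesic of $X$ stays near a {\it ladder}, the union of the corresponding geodesics in a family of surfaces. In those papers the surfaces come from a model, and one retracts onto the ladder. We use instead a family of Lipschitz surfaces, called {\it sheets}, which may cross one another freely. The retraction is replaced by three steps.

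First, any finite set of closed geodesics can be enclosed between two sheets. This is the shrinkwrapping of Calegari and Gabai \cite{CG}, in the form given by Soma \cite{soma}. Combined with an argument of Parsons \cite{parsons} on searching trees, it shows that the thick part of the convex core grows polynomially. In constant curvature, polynomial growth was conjectured by McMullen and proved in \cite{elc2} from the model.

Second, three points of $S^1$ have a centre in each sheet. The set of these centres is a {\it track}; compare Mosher's construction of sections \cite{mosher}. The thick part of a track projects to $M$ with bounded multiplicity, so it too grows polynomially. Detours in negative curvature are exponentially long, so tracks are quasiconvex at thick points. The chain inequality used here is Frink's, applied in the manner of Gerasimov \cite{gerasimov}.

Third, an intersection number and a counting argument pass from tracks to ladders. This gives Theorem \ref{ladder}, from which all the results above follow.

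\section{Preliminaries}

From now on $M$ is a $\kappa$-pinched product, and we identify $X$ with $\til S\times\R$. Except in Theorem \ref{modulus}, constants and the word {\it bounded} refer to quantities depending only on $\kappa$, the topological type of $S$, and the parameters named in the statement. The value of $C$ may change from line to line.

\subsection{Negatively Curved Spaces}

The words {\it hyperbolic} and {\it parabolic} refer to the action of $\Gamma$ on $\til S$. An element $u$ is {\it loxodromic} if its translation length $\ell(u)$ on $X$ is positive. Loxodromic elements are hyperbolic. Let $\Lambda\subset\partial X$ be the limit set and $\CC\subset X$ its closed convex hull. We use the following standard facts \cite{BH,bow-gf}.

\begin{itemize}
\item[(H1)] Triangles are $1$-thin and displacement functions are convex. The geodesic homotopy between two $L$-Lipschitz maps into $X$ consists of $L$-Lipschitz maps. If $y,y'$ subtend an angle at least $\theta$ at $x$, then $d(x,[y,y'])\le C(\theta)$.
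\item[(H2)] An isometry $u$ moves the midpoint of any segment $[w,uw]$ by at most $\ell(u)+C_0$, where $C_0$ is universal.
\item[(H3)] If $w$ is at distance $r$ from the axis of a loxodromic $u$, then $\sinh(d(w,uw)/2)\ge\cosh r\,\sinh(\ell(u)/2)$.
\item[(H4)] If $u$ fixes $\zeta\in\partial X$ and $d(w,uw)\le1$, then $u$ moves the point at distance $s$ along $[w,\zeta)$ by at most $\ell(u)+Ce^{-s}$.
\item[(H5)] Stabilizers in $\Gamma$ of points of $\partial X$ are virtually nilpotent, hence cyclic. Pairs of fixed points of loxodromics are dense in $\Lambda\times\Lambda$. Each point of $\CC$ is at bounded distance from a geodesic with both ends in $\Lambda$.
\end{itemize}

A map that respects cusps descends to a proper map $S\times J\to M$. By (H1), the geodesic homotopy between two such maps respects cusps.

\subsection{Thick Points}

Put $G_x(R)=\{g\in\Gamma:d(x,gx)\le R\}$.

\begin{lemma}\label{pack}
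Let $x\in X$ be $\ep$-thick. Then $|G_x(R)|\le C(\ep)e^{2\kappa R}$, and every point within $r$ of $x$ is $c(\ep)e^{-2\kappa r}$-thick.
\end{lemma}

\begin{proof}
By volume comparison, an $\ep$-separated subset of a ball of radius $R$ has at most $C(\ep)e^{2\kappa R}$ points. This gives the first claim. If $g\ne1$ moves $y\in B(x,r)$ by $\eta$, then the points $g^kx$ with $0\le k\le1/\eta$ are $\ep$-separated and lie within $r+1$ of $y$. This gives the second.
\end{proof}

\begin{lemma}\label{disp}
Given $\ep,B,D$ there is $C$ with the following property. Let $\beta$ be a path from $y$ to $y'$ in $X$, along which a fixed $g\ne1$ has displacement at most $B$. Then every $\ep$-thick point $x$ within $D$ of $[y,y']$ lies within $C$ of $\beta$.
\end{lemma}

\begin{proof}
By Lemma \ref{pack} we may assume $x\in[y,y']$, and some power $u=g^k$, with $k$ bounded, moves $x$ by more than $C_0+10$. The displacement of $u$ along $\beta$ is at most $kB$.

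Suppose $\ell(u)\ge1$. By (H3), $\beta$ stays a bounded distance from the axis of $u$. Its projection to the axis contains the segment between the projections of $y$ and $y'$, and $x$ is a bounded distance from that segment.

Suppose $\ell(u)<1$. Let $A$ be the convex set on which $u$ has displacement at most $C_0+1$. Then $d(x,A)>4$, while $y$ and $y'$ are within $kB/2$ of $A$ by (H2). Quadrilaterals are $2$-thin, so $x$ is within $kB/2+2$ of $y$ or $y'$.
\end{proof}

We need a version of the thick part that is stable under passing to nearby geodesics. By the Margulis lemma there is $\mu>0$ such that each $G_x(\mu)$ generates a cyclic group. Given $\ep$, use Lemma \ref{pack} to choose $\nu\in(0,\mu)$ such that no point within $30$ of a $\min(\ep,\mu)$-thick point is moved by $\nu$ or less by a nontrivial element. For a maximal cyclic subgroup $Z<\Gamma$, let $B_Z$ be the set of points moved at most $\nu$ by some nontrivial element of $Z$. Let $N_Z$ be its open $10$-neighborhood, and put
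$$X_0=X\setminus\textstyle\bigcup_Z N_Z.$$
Every $\ep$-thick point lies in $X_0$, and every point of $X_0$ is $\nu$-thick.

Distinct sets $B_Z$ are at least $30$ apart. Indeed, along a shorter connecting segment every point would be moved less than $\mu$ by a nontrivial element, and the maximal cyclic subgroup containing that element would be locally constant. Each $B_Z$ is a union of convex sets, any two of which meet, either along the axis of $Z$ or far along a ray to its fixed point. Hence $B_Z$ is $1$-quasiconvex.

\begin{lemma}\label{stable}
A geodesic segment of length $40$ whose midpoint is within $1$ of $X_0$ meets $X_0$.
\end{lemma}

\begin{proof}
Otherwise it lies in a single $N_Z$. Its ends are within $10$ of points $b,b'\in B_Z$. Its midpoint is then within $2$ of $[b,b']$, so within $3$ of $B_Z$. This contradicts $d(X_0,B_Z)\ge10$.
\end{proof}

Let $\Teich(S)$ be the space of marked complete finite area hyperbolic structures on $S$. For $\Sigma\in\Teich(S)$, the marking identifies $\partial\til\Sigma$ with $S^1$. We write $(a,b)_\Sigma$ for the geodesic of $\til\Sigma$ with ends $a,b\in S^1$. Thick points of $\til\Sigma$ are defined as for $X$.

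\begin{lemma}\label{surf}
Given $\ep,\theta>0$ there is $B$ with the following property. Let $\Sigma\in\Teich(S)$, let $z\in\til\Sigma$ be $\ep$-thick, and take two arcs of $S^1$, each of visual angle at least $\theta$ from $z$. Then some hyperbolic $g\in\Gamma$ with $d(z,gz)\le B$ has one fixed point in each arc.
\end{lemma}

\begin{proof}
Take counterexamples with $B\to\infty$, normalized so that $z$ is the centre of the disk. Along a subsequence the arcs converge, and the Fuchsian groups converge geometrically to a discrete group of coarea at most the area of $S$. The limit is a lattice, so it contains a hyperbolic element with one fixed point in the interior of each limiting arc. The elements approximating it give a contradiction.
\end{proof}

\subsection{Sheets}

The next result is \cite[Theorem 1]{tholozan} for closed surfaces and \cite[Theorem B]{sagman} for punctured ones. Both authors also let the representation vary. We need only the assertion for a fixed representation.

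\begin{theorem}[Tholozan, Sagman]\label{TS}
Let $\Gamma$ act isometrically on a Hadamard manifold $X'$ of curvature at most $-1$. Assume that it fixes no point at infinity, that it preserves no totally geodesic plane of curvature $-1$, and that peripheral elements have translation length zero. Consider the set of $\Sigma\in\Teich(S)$ admitting an equivariant $1$-Lipschitz map $\til\Sigma\to X'$ whose local Lipschitz constant is everywhere less than $1$. This set is homeomorphic to $\Teich(S)$.
\end{theorem}

Apply this to $X$ with distances divided by $3$. We obtain a nonempty path-connected set $\DD\subset\Teich(S)$. Every $\Sigma\in\DD$ admits an equivariant $3$-Lipschitz map $\til\Sigma\to X$. Every $\Sigma$ admitting an equivariant map with Lipschitz constant less than $3$ lies in $\DD$.

\smallskip

\noindent{\bf Definition:} A {\bf sheet} is a pair $(\Sigma,f)$, where $\Sigma\in\DD$ and $f:\til\Sigma\to X$ is equivariant and $4$-Lipschitz.

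\smallskip

Sheets respect cusps. We shall often use the following consequence of Lemma \ref{pack}: if $f(z)$ is within $r$ of an $\ep$-thick point, then $z$ is $\ep'$-thick, where $\ep'=\ep'(\ep,r)>0$.

\begin{lemma}\label{moves}
Let $0<\eta\le1/3$. Any two sheets are joined by finitely many moves of the following kinds. \\
(a) A geodesic homotopy, through sheets, between two sheets with the same $\Sigma$. \\
(b) Replacing a sheet $(\Sigma,f\circ h)$ by a sheet $(\Sigma',f)$, where $h:\til\Sigma\to\til\Sigma'$ is an equivariant $(1+\eta)$-bi-Lipschitz homeomorphism.
\end{lemma}

\begin{proof}
Subdivide a path in $\DD$ so finely that consecutive structures $\Sigma_j,\Sigma_{j+1}$ are related by such a homeomorphism $h_j$. Choose equivariant $3$-Lipschitz maps $f_j:\til\Sigma_j\to X$. Then $(\Sigma_j,f_{j+1}\circ h_j)$ is a sheet. By (H1), any two sheets with the same $\Sigma$ differ by a move (a).
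\end{proof}

\section{Enclosing Geodesics between Sheets}

\subsection{Shrinkwrapping}

\begin{prop}\label{wrap}
Let $\Delta$ be a finite set of primitive closed geodesics in $M$. There exist an embedded link $\Delta'$, obtained from $\Delta$ by a homotopy moving points at most $1$, a number $T$ with $\Delta'\subset S\times(-T,T)$, and sheets $(\Sigma_\pm,f_\pm)$, with the following property. Identify $\Sigma_\pm$ with $S$ by any homeomorphisms in the classes of the markings. Then there are equivariant homotopies
$$G^\pm:\til S\times[0,1]\to X\setminus\til{\Delta'},$$
respecting cusps, from the inclusions of $\til S\times\{\pm T\}$ to maps $G^\pm_1$ within distance $1$ of $f_\pm$. Here $\til{\Delta'}$ is the preimage of $\Delta'$.
\end{prop}

\begin{proof}
{\it The branched cover.} The geodesics have finitely many crossing points. Near each, replace the strands by nearby disjoint geodesic segments, and splice these in away from the crossings. This gives a link $\Delta'$ that is $C^\infty$-close to $\Delta$. A $C^2$-small conformal change of metric, supported near the splices, makes $\Delta'$ geodesic. We may assume that the new metric has curvature at most $-1/2$ and is $4/3$-bi-Lipschitz to the old one.

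Let $Y^\circ$ be the universal cover of $M\setminus\Delta'$ in the new metric, and let $Y$ be its completion. Small balls about points of $Y\setminus Y^\circ$ meet $Y^\circ$ in contractible sets. So maps of polyhedra into $Y$ can be pushed into $Y^\circ$ by arbitrarily small homotopies, one skeleton at a time. In particular $Y$ is simply connected. A completed cover branched over a geodesic link retains the upper curvature bound \cite{allcock}; see \cite{soma} for constant curvature. Hence $Y$ is a complete CAT$(-1/2)$ space. There is a natural $4/3$-Lipschitz map $\pi:Y\to X$.

Choose $T$ with $\Delta'\subset S\times(-T,T)$. We treat the level $T$, the level $-T$ being the same. The homomorphism $\pi_1(S\times\{T\})\to\pi_1(M\setminus\Delta')$ gives an action of $\Gamma$ on $Y$ for which $\pi$ is equivariant. The inclusion of $\til S\times\{T\}$ lifts to an equivariant map $j:\til S\to Y^\circ$. We shall find $\Sigma\in\Teich(S)$ and an equivariant $2$-Lipschitz map $F:\til\Sigma\to Y$.

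\smallskip

{\it Surfaces with punctures.} Let $\gamma$ generate a parabolic subgroup. For small $\eta$, the convex set $\{y:d(y,\gamma y)\le\eta\}$ misses $\til{\Delta'}$ and the region where the metric was changed. It has a $\gamma$-invariant isometric lift to $Y^\circ$ containing the $j$-image of a horoball. This lift determines a point of $\partial Y$ fixed by $\gamma$, and $\gamma$ preserves the Busemann functions there. Different parabolic points of $S^1$ give different points of $\partial Y$, since they give different points of $\partial X$.

Take an ideal triangulation of $S$, and send each lifted edge to the geodesic of $Y$ with the corresponding ends. Passing to the limit in the comparison inequality, we see that each resulting triangle is the image of the boundary of an ideal triangle of curvature $-1/4$, under a $1$-Lipschitz map that is isometric on each side. A $1$-Lipschitz map from a subset of the plane of curvature $-1/4$ to a complete CAT$(-1/4)$ space has a $1$-Lipschitz extension to the plane \cite{LS}. So we can extend over the triangles equivariantly.

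Glue the model triangles according to their maps on the edges. Horocyclic arcs join points with equal Busemann function in $Y$, so horocycles close up around the punctures. The glued surface is therefore complete. Rescaling to curvature $-1$ gives $\Sigma$ and $F$.

\smallskip

{\it Closed surfaces} (compare \cite{MB}). Some simple loop $\gamma$ is loxodromic. Indeed, if $\gamma_1,\gamma_2$ are simple loops crossing once and $\gamma_1$ is not loxodromic, then the simple loop $\gamma_1^n\gamma_2$ is loxodromic for large $n$. Extend $\gamma$ to a one-vertex triangulation of $S$. Since $\pi$ is Lipschitz, $\gamma$ has positive translation length on $Y$, and so has an axis there. Send a lift of the vertex to this axis, and extend equivariantly with geodesic edges.

The two ends of the edge $\gamma$ make an angle $\pi$. So the angles of the triangles around the vertex add up to at least $2\pi$, and so do their comparison angles in curvature $-1/2$. The comparison angles in curvature $-1/4$ add up to strictly more than $2\pi$. This is because the angles of a nondegenerate triangle strictly increase, while if all the triangles are degenerate the sum is at least $6\pi$.

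Attach to $Y$ a segment of small length $\eta$ at each point of the orbit of the vertex, and move the vertices to the free ends. The space is still CAT$(-1/2)$. All comparison triangles are now nondegenerate, and the angle sum still exceeds $2\pi$. Glue the comparison triangles, map them in by \cite{LS}, and collapse the added segments. We get an equivariant $1$-Lipschitz map to $Y$ from the universal cover of a surface of curvature $-1/4$ with one cone angle greater than $2\pi$. Let $\Sigma$ be the hyperbolic surface conformal to it. By the Ahlfors-Schwarz lemma, the conformal map from $\Sigma$ to the cone surface is $2$-Lipschitz. This gives $F$.

\smallskip

{\it Conclusion.} The map $f_+=\pi F$ is $8/3$-Lipschitz, so $(\Sigma,f_+)$ is a sheet. Consider the geodesic homotopy in $Y$ from $j$ to $F$. By convexity of displacement, its projection to $X$ respects cusps. Hence the homotopy lies in $Y^\circ$ outside a cocompact set. Push it equivariantly into $Y^\circ$ by a small perturbation on a cocompact set, keeping $j$ fixed, and project to $X$. This is $G^+$.
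\end{proof}

\begin{cor}\label{cross}
Let $h$ be loxodromic with axis $\sigma\subset X$. Let $u$ be a hyperbolic element whose fixed points $c,c'\in S^1$ separate those of $h$. Then there are sheets $(\Sigma_\pm,f_\pm)$ and points $y_\pm\in f_\pm((c,c')_{\Sigma_\pm})$ such that $\sigma$ passes within $2$ of $[y_-,y_+]$.
\end{cor}

\begin{proof}
Apply Proposition \ref{wrap} to the projection of $\sigma$, and let $\sigma'$ be the lift of $\Delta'$ corresponding to $\sigma$. Let $\beta_\pm:\R\to\til S$ parametrize $(c,c')_{\Sigma_\pm}$, with $\beta_\pm(s+1)=u\beta_\pm(s)$.

The line $\sigma'$ lies in $\til S\times(-T,T)$. Its projection to $\til S$ is $h$-periodic, so it runs between the fixed points of $h$. These lie on opposite sides of $\beta_-$. Hence $\sigma'$ has odd intersection number with the strip $\beta_-\times[-T,T]$. In $X/\langle u\rangle$ the strip becomes a compact annulus, and $\sigma'$ embeds as a proper line.

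Form a second strip by joining $G^-_1\beta_-(s)$ to $G^+_1\beta_+(s)$ by a geodesic, for each $s$. Its boundary is obtained from that of the first strip by moving $\beta_-$ to $\beta_+$ within the level $T$ and then applying $G^\pm$. These homotopies miss $\sigma'$. Geodesic straightening extends them to a homotopy between the two annuli. So the second strip meets $\sigma'$. It lies within $1$ of the geodesic strip between $f_-\beta_-$ and $f_+\beta_+$, and $\sigma'$ lies within $1$ of $\sigma$.
\end{proof}

\subsection{Polynomial Growth}

\begin{prop}\label{growth}
Given $\ep,r$ there is $m$ with the following property. Let $A\subset\CC/\Gamma$ be a $1$-separated set of $\ep$-thick points. Suppose each point of $A$ is reached from a fixed $a_0\in A$ by at most $k$ steps within $A$, each of length at most $r$. Then $|A|\le(k+2)^m$.
\end{prop}

\begin{proof}
Choose a tree with vertex set $A$, rooted at $a_0$, of depth at most $k$, whose adjacent vertices are at most $r$ apart. Its valence is at most a constant $v$.

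\smallskip

{\it A sweepout.} By (H5), each $a\in A$ is a bounded distance from a closed geodesic. Apply Proposition \ref{wrap} to these geodesics, and choose $a'\in\Delta'$ with $d(a,a')\le C_1$, where $C_1$ is a constant. Concatenate the geodesic homotopy from $G^-_1$ to $f_-$, the moves of Lemma \ref{moves} from $f_-$ to $f_+$, and the geodesic homotopy from $f_+$ to $G^+_1$. At a move (b) we transport the identification with $S$ by $h$, so that the map does not change. The result is a proper homotopy $F_t:S\to M$, $0\le t\le1$, with each $F_t$ within distance $1$ of a sheet.

There is another homotopy with the same ends: $G^-$ reversed, then the inclusion of $S\times[-T,T]$, then $G^+$. It has degree one mod $2$ at each point of $\Delta'$. Geodesic interpolation between the two homotopies is proper, so $F$ also has degree one at these points.

Say that a time $t$ {\it hits} $a\in A$ if $F_t(S)$ meets the closed ball of radius $r+C_1$ about $a$. The times hitting $a$ form a closed set. If $t$ does not hit $a$, the {\it color} of $a$ at time $t$ is the mod $2$ degree of $F|_{S\times[0,t]}$ at $a'$. Add formal times $[-1,0)$ and $(1,2]$ which hit nothing, and at which all colors are $0$ and $1$ respectively. Then the following hold.

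(i) The color of $a$ is locally constant on the times that do not hit $a$.

(ii) Adjacent vertices $a,b$ that are not hit have the same color. To see this, join $a'$ to $b'$ by a path within $r+C_1$ of $a$. The difference of the colors is the sum of the intersection numbers of this path with $F_t$ and $F_0$. The first is zero. So is the second, since $F_0$ is properly homotopic off $\Delta'$ to $S\times\{-T\}$, which does not separate $a'$ from $b'$.

(iii) Each time hits at most $m_0$ vertices, where $m_0$ is a constant. Indeed, points of a sheet that map within $r+C_1+1$ of $A$ are $\ep'$-thick. By the area bound, the $\ep'$-thick part of $\Sigma$ is covered by boundedly many unit disks. The image of each disk is near boundedly many points of $A$.

\smallskip

{\it Searching the tree.} Say that an interval $[s,t]$ {\it sweeps} a subtree $U$ if neither $s$ nor $t$ hits a vertex of $U$, and $U$ has different colors at these two times. Call $U$ {\it $j$-wide} if every interval that sweeps it contains a time hitting at least $j$ of its vertices. Every nonempty subtree is $1$-wide, by (i). A subtree containing a $j$-wide subtree is $j$-wide. The whole tree is swept by $[-1,2]$, so it is not $(m_0+1)$-wide.

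{\bf Claim:} Suppose $U$ contains three disjoint $j$-wide subtrees, any two of which are joined by a path in $U$ missing the third. Then $U$ is $(j+1)$-wide.

Suppose instead that $[s,t]$ sweeps $U$ and that no time in it hits more than $j$ vertices of $U$. Call a time in $[s,t]$ {\it critical} if it is $s$ or $t$, or if it hits $j$ vertices of one of the three subtrees. At a critical time, by (ii), at least two of the three subtrees are not hit and share a color. By (i), this color is locally constant on the closed set of critical times. It differs at $s$ and $t$. So it differs at two critical times $s'<t'$ with no critical time between them. At least one of the three subtrees carries the shared color at both $s'$ and $t'$, and is therefore swept by $[s',t']$. Since it is $j$-wide, there is a critical time strictly between $s'$ and $t'$. This contradiction proves the Claim.

Let $U(a)$ consist of $a$ and its descendants. Let $n_j$ be the largest size of a subtree $U(a)$ that is not $(j+1)$-wide, with $n_j=0$ if there is none. Thus $n_0=0$. In such a subtree, with $j\ge1$, consider the vertices $b$ for which $U(b)$ is $j$-wide. By the Claim, no three of them are pairwise incomparable in the order of descent. So they lie on two paths from $a$, and number at most $2k+1$. Removing them leaves at most $v(2k+1)$ subtrees $U(b)$, none of which is $j$-wide. Hence
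$$n_j\le(2k+1)(1+vn_{j-1}).$$
Since $|A|\le n_{m_0}$, the proposition follows.
\end{proof}

\section{Construction of Quasiconvex Sets}

For distinct $a,b,c\in S^1$, let $p_\Sigma(a,b;c)$ be the foot of the perpendicular from $c$ to $(a,b)_\Sigma$. Define the {\bf track} and the {\bf ladder} by
$$V(a,b,c)=\{f(p_\Sigma(a,b;c))\},\qquad\LL(a,b)=\textstyle\bigcup f((a,b)_\Sigma),$$
where $(\Sigma,f)$ ranges over all sheets. Every point of $(a,b)_\Sigma$ is the foot of some perpendicular, so $\LL(a,b)=\bigcup_cV(a,b,c)$.

\subsection{Tracks}

\begin{lemma}\label{mult}
Given $\ep,r$ there is $N$ such that, for every $\ep$-thick $x$ and every track $V$, at most $N$ elements $g\in\Gamma$ satisfy $d(x,gV)\le r$.
\end{lemma}

\begin{proof}
Let $V=V(a,b,c)$, so that $gV=V(ga,gb,gc)$. For each such $g$ choose a sheet $(\Sigma,f)$ such that $z=p_\Sigma(ga,gb;gc)$ satisfies $d(f(z),x)\le r+1$. Then $z$ is $\ep'$-thick. By Lemma \ref{surf} there are arcs $I_1\ni ga$, $I_2\ni gb$, $I_3\ni gc$, of visual angle at most $1/10$ from $z$, whose endpoints are fixed by hyperbolic elements moving $z$ a bounded distance. These elements lie in $G_x(R)$ for a constant $R$. By Lemma \ref{pack}, only boundedly many boxes $I_1\times I_2\times I_3$ arise as $g$ varies.

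Fix one of these boxes, together with $g,\Sigma,z$ that produced it. If $g'(a,b,c)$ lies in the box, then $g'g^{-1}z=p_\Sigma(g'a,g'b;g'c)$ is a bounded distance from $z$. Since $z$ is $\ep'$-thick, there are boundedly many such $g'$.
\end{proof}

\begin{prop}\label{track}
Given $\ep,D$ there is $C$ with the following property. If $y,y'$ lie in a track $V$, then every $\ep$-thick point $x$ within $D$ of $[y,y']$ lies within $C$ of $V$.
\end{prop}

\begin{proof}
Let $\Pi:X\to\CC$ be the nearest point projection, which is equivariant and $1$-Lipschitz. If $(\Sigma,f)$ is a sheet, so is each stage of the geodesic homotopy from $f$ to $\Pi f$. Thus $[w,\Pi w]\subset V$ for every $w\in V$. By thinness of quadrilaterals and Lemma \ref{pack}, we may therefore assume that $y,y'\in\CC$ and $x\in[y,y']$, after decreasing $\ep$. We may also assume $y\ne y'$.

If $\eta$ is small, a $(1+\eta)$-bi-Lipschitz homeomorphism of $\Hy^2$ takes the foot of any triple to within $1/4$ of the foot of the image triple. Lemma \ref{moves}, followed by $\Pi$, thus gives a sequence $y=y_0,\dots,y_n=y'$ in $V\cap\CC$ with $d(y_i,y_{i+1})\le1$. Take $n$ minimal. Then nonconsecutive points are more than $1$ apart.

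Let $X_0$ be the set associated with $\ep$ in Section 2.2, so that $x\in X_0$. Let $W$ be the set of points of $\CC$ within $21$ of $X_0$. Its points are $\ep'$-thick. For $w,w'\in\CC$ put
$$\tr(w,w')=([w,w']\cap X_0)\cup(\{w,w'\}\cap W)\subset W.$$
By thinness of triangles and Lemma \ref{stable}, each point of $\tr(w,w'')$ is within $21$ of a point of $\tr(w,w')\cup\tr(w',w'')$.

Let $W_k$ be the set of points reached from $x$ by at most $k$ steps within $W$, each of length at most $21$. Let $k(w,w')$ be the least $k$ for which $W_k$ meets $\tr(w,w')$, or $\infty$ if there is none. Put $\rho(w,w')=2^{-k(w,w')/2}$. The preceding paragraph shows that
$$\rho(w,w'')\le\sqrt2\,\max\{\rho(w,w'),\rho(w',w'')\}.$$
It follows that, along any chain, $\rho$ of the endpoints is at most twice the sum $s$ of $\rho$ over the links. This is clear if $s=0$. Otherwise, split the chain into an initial part of sum at most $s/2$, one link, and a final part of sum at most $s/2$. By induction, $\rho$ is at most $s$ across each nonempty part, and two applications of the displayed inequality finish the argument. Since $x\in\tr(y,y')$, we obtain
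\begin{equation}\label{chain}
1\le2\sum_{i<n}2^{-k_i/2},\qquad k_i=k(y_i,y_{i+1}).
\end{equation}

We now count the indices with $k_i\le k$. Let $A$ be a maximal $1$-separated subset of the image of $W_k$ in $M$, containing the image of $x$. Proposition \ref{growth} applies with $r=23$ and gives $|A|\le(k+2)^m$. If $k_i\le k$, then $y_i$ is within $2$ of a lift of a point of $A$. By Lemma \ref{mult}, each point of $A$ has boundedly many lifts within $2$ of $V$. Each lift is within $2$ of boundedly many $y_i$. So there are at most $C(k+2)^m$ such indices.

Choose a constant $k_0$ with $2\sum_{k\ge k_0}C(k+2)^m2^{-k/2}<1$. By (\ref{chain}), some $k_i$ is less than $k_0$. Then $d(x,y_i)\le21k_0+1$.
\end{proof}

\subsection{Ladders}

\begin{theorem}\label{ladder}
Given $\ep$ there is $R$ with the following property. Let $h$ be loxodromic, with fixed points $a,b\in S^1$ and axis $\sigma\subset X$. Then every $\ep$-thick point $x\in\sigma$ lies within $R$ of $\LL(a,b)$.
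\end{theorem}

\begin{proof}
Fix a sheet $(\Sigma_0,f_0)$ and put $\lambda=(a,b)_{\Sigma_0}$. Suppose $d(x,\LL(a,b))>R$, where $R$ will be chosen last. For $z\in\lambda$, let $\theta(z)$ be the angle at $x$ between $f_0(z)$ and the positive direction of $\sigma$. The path $f_0(\lambda)$ is $h$-periodic, so $\theta$ is continuous and tends to $0$ and $\pi$ at the two ends. Let $\ep_0$ be a Margulis constant for $\Hy^2$, and put
$$P=\{z\in\lambda: z\text{ is $\ep_0$-thick and }\pi/4\le\theta(z)\le3\pi/4\}.$$

For $z\in P$, Lemma \ref{surf} gives a hyperbolic $u$ with $d(z,uz)\le B_1$, whose fixed points $c,c'$ are within angle $1/10$ of the two ends of the perpendicular to $\lambda$ at $z$. Thus $c,c'$ separate $a,b$. The geodesic $(c,c')_{\Sigma_0}$ passes within $1$ of $z$, and the feet of $c$ and $c'$ on $\lambda$ are within $1$ of $z$.

\smallskip

{\bf Step 1:} {\it $\LL(c,c')$ passes within $R_1$ of $x$, where $R_1$ does not depend on $R$.}

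Take $y_\pm$ from Corollary \ref{cross}, and take $w\in\sigma$ within $2$ of $[y_-,y_+]$. Since $z\in P$, the geodesic $[f_0(z),w]$ passes a bounded distance from $x$, by (H1). Choose $y_0\in f_0((c,c')_{\Sigma_0})$ within $4$ of $f_0(z)$. Choose $e_\pm$ with $y_\pm\in V(c,c',e_\pm)$, and put $y'_\pm=f_0(p_{\Sigma_0}(c,c';e_\pm))$. By thinness of triangles, $x$ is a bounded distance from one of the four geodesics
$$[y_0,y'_\pm],\qquad[y'_\pm,y_\pm].$$
The first two have their ends on $f_0((c,c')_{\Sigma_0})$, along which $u$ has displacement at most $4B_1$. Each of the last two has its ends in a track contained in $\LL(c,c')$. Lemma \ref{disp} or Proposition \ref{track} completes Step 1.

\smallskip

{\bf Step 2:} {\it Labelling the points of $P$.}

By Step 1 there are a sheet $(\Sigma,f)$ and a point $z'\in(c,c')_\Sigma$ with $d(f(z'),x)\le R_1$. This point is $\ep'$-thick. Lemma \ref{surf} gives a hyperbolic element $g_z$ with $d(z',g_zz')\le B_2$, whose fixed points are within angle $1/10$ of the two ends of the perpendicular to $(c,c')_\Sigma$ at $z'$. Then $g_z\in G_x(2R_1+4B_2)$, so the label $g_z$ takes at most $N$ values. Neither $B_2$ nor $N$ depends on $R$.

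The geodesic $(a,b)_\Sigma$ meets $(c,c')_\Sigma$ and is at distance at least $(R-R_1)/4$ from $z'$. If $R$ is large, then, seen from $z'$, both $a$ and $b$ are within angle $1/10$ of the same end of $(c,c')_\Sigma$. So the two fixed points of $g_z$ lie in one component of $S^1\setminus\{a,b\}$. They separate $c$ from $c'$. Hence one of $c,c'$ lies between them in that component. Call it $e_z$.

\smallskip

{\bf Step 3:} {\it Points with equal labels are visually close.}

Put $\tau=1/(10N)$ and $B=\max(B_2+4,\ep_0)$. Call a subset of $\LL(a,b)$ {\it small} if any two of its points subtend an angle at most $\tau$ at $x$. If $R$ is large enough, then by (H1), Proposition \ref{track} and Lemma \ref{disp}, the following sets are small:

(i) every track $V(a,b,e)$;

(ii) $f(J)$, for any sheet $(\Sigma,f)$ and any interval $J\subset(a,b)_\Sigma$ that has length at most $1$, or along which some nontrivial element has displacement at most $B$.

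Fix a label $g$, and a sheet $(\Sigma,f)$ on which $g$ has translation length at most $B_2$. Let $J\subset(a,b)_\Sigma$ be the segment between the feet of the fixed points of $g$. By plane hyperbolic geometry, either $J$ has length at most $1$, or it lies within $2$ of the axis of $g$. In both cases $f(J)$ is small.

Suppose $g_z=g$. In the sequence
$$f_0(z),\qquad f_0(p_{\Sigma_0}(a,b;e_z)),\qquad f(p_\Sigma(a,b;e_z)),$$
consecutive points subtend an angle at most $\tau$, by (ii) and (i). The last point lies in $f(J)$, by the choice of $e_z$. Hence $\{\theta(z):z\in P,\ g_z=g\}$ has diameter at most $5\tau$.

\smallskip

{\bf Step 4:} {\it The contradiction.}

Along each component of the set of points of $\lambda$ that are not $\ep_0$-thick, a single nontrivial element has displacement less than $\ep_0$. By (ii), $\theta$ varies by at most $\tau$ on the closure of such a component. In particular the component is not all of $\lambda$, so it has an $\ep_0$-thick endpoint. It follows that every number in $[\pi/3,2\pi/3]$ is within $\tau$ of $\theta(P)$. By Step 3, this interval is covered by $N$ sets of diameter at most $7\tau$. Thus $\pi/3\le7N\tau=7/10$, which is false.
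\end{proof}

\begin{cor}\label{arcs}
Given $\ep,D$ there is $R$ with the following property. Suppose an $\ep$-thick point $x$ lies within $D$ of the axis of a loxodromic $h$. Then each arc of $S^1$ bounded by the fixed points of $h$ contains both fixed points of a hyperbolic element of $G_x(R)$.
\end{cor}

\begin{proof}
By Lemma \ref{pack} and Theorem \ref{ladder}, there are a sheet $(\Sigma,f)$ and a point $z$ on the axis of $h$ in $\til\Sigma$ with $d(f(z),x)$ bounded. The point $z$ is $\ep'$-thick, and each arc has visual angle $\pi$ from it. Apply Lemma \ref{surf}.
\end{proof}

\section{Cannon-Thurston Maps}

\subsection{The Boundary Map}

\begin{prop}\label{bdry}
There is a continuous equivariant map $\phi:S^1\to\partial X$ taking the attracting fixed point of each loxodromic to its attracting fixed point. Moreover, given $\ep,D$ there is $R$ with the following property. Suppose $\phi(a)\ne\phi(b)$, and an $\ep$-thick point $x$ lies within $D$ of the geodesic $(\phi(a),\phi(b))$. Then each closed arc bounded by $a,b$ contains both fixed points of a hyperbolic element of $G_x(R)$.
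\end{prop}

\begin{proof}
Let $E\subset S^1$ be the set of attracting fixed points of loxodromics. It is invariant and nonempty, hence dense. Stabilizers of points of $S^1$ and of $\partial X$ are cyclic, so $\phi$ is well defined and injective on $E$.

We first prove the second assertion for $a,b\in E$. Let them be the attracting points of $h_1,h_2$. The repelling points of $h_1,h_2$ are distinct, both in $S^1$ and in $\partial X$. So for large $n$ the element $h_2^nh_1^{-n}$ is loxodromic, and its fixed points tend to $a,b$ in $S^1$ and to $\phi(a),\phi(b)$ in $\partial X$. Apply Corollary \ref{arcs} with $D+1$. Since $G_x(R)$ is finite, the conclusion passes to the limit.

Suppose $\phi$ is not uniformly continuous on $E$. Then there are $a_n,b_n\in E$ with a common limit, such that $\phi(a_n)\to\xi$ and $\phi(b_n)\to\eta\ne\xi$. Take any $x\in(\xi,\eta)$. It is $\ep$-thick for some $\ep>0$. For large $n$, the short arc between $a_n$ and $b_n$ must contain two distinct points of a fixed finite set, which is impossible.

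Hence $\phi$ extends continuously and equivariantly to $S^1$. The second assertion follows for all $a,b$ by approximating them from $E$, increasing $D$ by $1$ again.
\end{proof}

\subsection{Proof of Theorem}

\begin{theorem}\label{ct}
Let $M$ be a $\kappa$-pinched product, and let $i:\til S\to X$ be an equivariant map that respects cusps. Then $i\cup\phi:\til S\cup S^1\to X\cup\partial X$ is continuous. The limit set equals $\phi(S^1)$ and is locally connected.
\end{theorem}

\begin{proof}
Let $z_n\in\til S$ tend to $a\in S^1$. It suffices to find a subsequence along which $i(z_n)\to\phi(a)$.

Suppose first that $z_n=g_nw_n$, with $w_n$ in a compact set. Along a subsequence, $g_nc\to a$ for all $c\in S^1$ with at most one exception. Choose two such points $c,c'$ with $\phi(c)\ne\phi(c')$. Both ends of the geodesic $g_n(\phi(c),\phi(c'))$ tend to $\phi(a)$. The distance from $i(z_n)$ to this geodesic is bounded independently of $n$, so $i(z_n)\to\phi(a)$.

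Otherwise we may assume $z_n\in g_nH$, where $H$ is a horoball covering an embedded cusp neighborhood. Let $\gamma$ generate its stabilizer. We take $H$ small enough that $i(H)$ lies in the convex set $Q=\{y:d(y,\gamma y)\le1\}$.

If $g_nH=gH$ for all $n$, then $a$ is fixed by $g\gamma g^{-1}$. By equivariance, $\phi(a)$ is the unique fixed point of this element in $\partial X$, and hence the only ideal point of $gQ$. Since $i$ is proper, $i(z_n)\to\phi(a)$.

If the $g_nH$ are distinct, fix $w\in H$. Then $g_nw\to a$, so $i(g_nw)\to\phi(a)$ by the first case. The elements $g_n\gamma g_n^{-1}$ are distinct, so the convex sets $g_nQ$ leave every compact set. They contain both $i(g_nw)$ and $i(z_n)$. Hence $i(z_n)\to\phi(a)$.

Thus $\Lambda=\phi(S^1)$. A continuous image of a circle in a metric space is locally connected.
\end{proof}

\section{Regularity of Cannon-Thurston Maps}

\subsection{Counting Arcs with Large Image}

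Fix an $\ep$-thick point $o$, and let $X_0$ be the set associated with $\ep$ in Section 2.2. For $\xi\in\partial X$, let $\xi_s$ be the point at distance $s$ along $[o,\xi)$. For $t\ge0$, call a closed arc $I\subset S^1$ {\bf $t$-large} if $\phi(I)$ has $d_o$-diameter at least $e^{-t}$.

\begin{lemma}\label{count}
Given $\ep$ there is $C$ such that the following hold. \\
1) Every $t$-large arc contains both fixed points of a hyperbolic element $g$ with $d(o,go)\le(2+4\kappa)t+C$. \\
2) A family of $t$-large arcs with disjoint interiors has at most $C(1+t)e^{q_\kappa t}$ members.
\end{lemma}

\begin{proof}
Let $I$ be $t$-large and put $K=\phi(I)$. A {\it witness} for $I$ is a point $y=\xi_s\in X_0$ with $\xi\in K$ and $s\ge t+1$. Since $K$ is connected, it then contains a point $\eta$ with $d_o(\xi,\eta)=e^{-s}$, and $y$ is a bounded distance from $(\xi,\eta)$. By Proposition \ref{bdry}, $I$ contains both fixed points of a hyperbolic element of $G_y(R)$, where $R$ is a constant. In a family with disjoint interiors, at most two arcs contain a given point. By Lemma \ref{pack}, therefore, only boundedly many members of the family have witnesses in a given unit ball.

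We claim that $I$ has a witness with
\begin{equation}\label{wit}
d(o,y)\le(1+2\kappa)t+C.
\end{equation}
This gives (1). It also gives (2) for $\kappa>1$, since a ball of radius $r$ is covered by $Ce^{2\kappa r}$ unit balls.

If $\xi_{t+1}\in X_0$ for some $\xi\in K$, take this point. Otherwise the connected set $\{\xi_{t+1}:\xi\in K\}$ lies in a single $N_Z$. The group $Z$ has at most two fixed points in $\partial X$. Since $K$ is connected, some $\xi\in K$ is at distance at least $e^{-t}/5$ from each of them. Thus $(\xi|\zeta)_o\le t+2$ for each fixed point $\zeta$.

Suppose $s\ge t+1$ and $\xi_s\in N_Z$. Some nontrivial $u\in Z$ moves a point $w$ within $10$ of $\xi_s$ by at most $\nu$, and we may assume $\nu\le1$. Each ray $[w,\zeta)$ passes a bounded distance from $\xi_t$. If $u$ is loxodromic, $w$ is consequently at distance at least $s-t-C$ from its axis, and $\ell(u)\le Ce^{t-s}$ by (H3). In either case, (H4) gives a point within $t+C$ of $o$ that $u$ moves by at most $Ce^{t-s}$. Lemma \ref{pack} now yields $s-t\le2\kappa t+C$. So the first point $y$ at which the ray leaves $N_Z$ after time $t+1$ is a witness satisfying (\ref{wit}).

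\smallskip

It remains to prove (2) for $\kappa=1$. The witnesses of the form $\xi_{t+1}$ are covered by $Ce^{2t}$ unit balls. Consider a witness $y=\xi_s$ of the second kind. Now $X=\Hy^3$, and $N_Z$ is a horoball or a round tube. Let $\beta$ be the signed distance to its boundary, positive inside. Put $s_Z=d(o,N_Z)\le t+1$. Choose the fixed point $\zeta$ that maximizes $t'=(\xi|\zeta)_o$.

We have $\beta(\xi_{t'})\le t'-s_Z$. After time $t'$ the ray moves away from the rays joining $o$ to the fixed points of $Z$, so $\beta$ decreases at unit rate up to a bounded error. Hence $s-t'\le t'-s_Z+C$ if $s\ge t'$. Since $t'\le t+2$ and $s\ge t+1$, in all cases
$$d(y,\zeta_t)\le|s-t'|+|t-t'|+C\le t-s_Z+C.$$
So the witnesses arising from $Z$ are covered by $Ce^{2(t-s_Z)}$ unit balls. The sets $N_Z$ are $10$ apart, so at most $Ce^{2j}$ of them have $s_Z\in[j,j+1]$. Summing over the integers $0\le j\le t+1$ gives $C(1+t)e^{2t}$ unit balls in all.
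\end{proof}

\subsection{H\"older Parametrizations}

\begin{theorem}\label{holder}
Given $0<\alpha<1/q_\kappa$ and $\ep>0$, there is $C$, depending only on $\alpha,\ep,\kappa$ and the topological type of $S$, with the following property. If $o$ is $\ep$-thick, then there is a homeomorphism $\psi$ of $S^1$ such that $\phi\psi:S^1\to(\partial X,d_o)$ is $\alpha$-H\"older with constant $C$.
\end{theorem}

\begin{proof}
Put $q=1/\alpha>q_\kappa$. Note that $d_o\le1$. By Lemma \ref{count}, for any partition of the circle into arcs $I_j$,
$$\sum_j(\diam\phi(I_j))^q\le\sum_{n\ge1}C(1+n)e^{q_\kappa n}e^{-q(n-1)}=:C'<\infty.$$
The rest is the usual reparametrization of a path of finite $q$-variation. Regard $\phi$ as a closed path on $[0,1]$. Let $v(s)$ be the supremum of $\sum d_o(\phi(s_j),\phi(s_{j+1}))^q$ over partitions of $[0,s]$. Then $v\le C'$, and $v$ is continuous because $\phi$ is continuous with finite $q$-variation. For $s<s'$ we have $d_o(\phi(s),\phi(s'))^q\le v(s')-v(s)$. Take $\psi$ to be the inverse of $s\mapsto(s+v(s))/(1+v(1))$.
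\end{proof}

\begin{cor}\label{geomlim}
Let $\Gamma_n$ be surface Kleinian groups of one topological type, converging geometrically to a non-elementary Kleinian group $G$, and let $0<\alpha<1/2$. After reparametrization, a subsequence of their Cannon-Thurston maps converges uniformly to an $\alpha$-H\"older map of $S^1$ onto the limit set $\Lambda_G$. In particular $\Lambda_G$ is locally connected.
\end{cor}

\begin{proof}
Fix $o\in\Hy^3$. Since $G$ is discrete and the $\Gamma_n$ are torsion-free, there is $\ep>0$ such that $o$ is $\ep$-thick for every $\Gamma_n$, and $G$ is torsion-free. Theorem \ref{holder} and the Arzel\`a-Ascoli theorem give an $\alpha$-H\"older uniform limit. Let $K$ be its image. Fixed points of loxodromics of $G$ are limits of fixed points of loxodromics of $\Gamma_n$, so $\Lambda_G\subset K$.

Conversely, let $\xi\in K$, and choose $\eta\in K$ different from $\xi$. Let $x\in(\xi,\eta)$. For large $n$, either $x$ is not $1$-thick for $\Gamma_n$, or Proposition \ref{bdry} applies to it with $\ep=D=1$. In the limit, some nontrivial element of $G$ moves $x$ by at most a constant independent of $x$. Letting $x\to\xi$ shows that $\xi$ is not in the domain of discontinuity of $G$.
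\end{proof}

\subsection{Modulus of Continuity}

Recall the functions $\omega$ and $\delta$ from Section 1.1. Here constants may depend on the hyperbolic structure of $S$, on $M$ and on the base points.

\begin{theorem}\label{modulus}
For each $\kappa$-pinched product with base points $z_0,o$, there is $C$ such that for all $N\ge1$,
$$C^{-1}e^{-\delta(N)}\le\omega(e^{-N})\le Ce^{-\delta(N)/(2+4\kappa)}.$$
\end{theorem}

\begin{proof}
For the upper bound we may assume that $N$ is large. Let $I$ be a closed arc of angle at most $e^{-N}$ from $z_0$, and write $\diam\phi(I)=e^{-t}$. Let $g$ be given by Lemma \ref{count}(1). Its axis in $\til S$ has both ends in $I$, so it is at distance at least $N$ from $z_0$. Lengths of closed geodesics on $S$ are bounded below. Hence (H3), applied in $\Hy^2$, gives $d(z_0,gz_0)\ge2N-C\ge N$. Therefore $\delta(N)\le(2+4\kappa)t+C$, as required.

For the lower bound, fix two short, nearly antipodal arcs $I_1,I_2$ whose endpoints are attracting fixed points of loxodromics. The endpoints of each arc have distinct images under $\phi$. Let $g$ realize $\delta(N)$. Seen from $z_0$, one of the arcs, say $I_1$, is at angle at least $1$ from $g^{-1}z_0$. On that arc the derivative of $g$ is at most a universal multiple of $e^{-d(z_0,gz_0)}$. If the arcs were chosen short enough, $gI_1$ thus has angle at most $e^{-N}$. With $a,b$ the endpoints of $I_1$, we get
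$$\omega(e^{-N})\ge d_o(g\phi(a),g\phi(b))\ge e^{-d(o,go)}d_o(\phi(a),\phi(b))\ge C^{-1}e^{-\delta(N)}.$$
This proves the lower bound.
\end{proof}

\end{document}
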